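\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Uniqueness of $N$-soliton states of relativistic scalar fields}
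\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a solution of $\pd_t^2\phi-\Delta\phi+W'(\phi)=0$ which
converges in the energy space to a sum of solitons with distinct velocities
does so exponentially fast. It follows that multi-kinks on the line are unique
for every potential with nondegenerate vacua, and that the solutions of the
subcritical focusing Klein--Gordon equation in dimension $d\le6$ which converge
to $N$ given ground states form an $N$-parameter family. Earlier results of
Chen--Jendrej and Friederich assume either a rate of convergence or the absence
of internal modes and resonances.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This paper concerns the uniqueness of solutions to
\begin{equation}
  \label{eq:KG}
\pd_t^2\phi-\Delta\phi+W'(\phi)=0\quad\text{for $t\in\R$ and $x\in\R^d$}
\end{equation}
that split into $N$ solitons as $t\to\infty$. The field $\phi$ is real.
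Equation \eqref{eq:KG} conserves the energy
$$E=\int_{\R^d}\left(\frac12\phi_t^2+\frac12|\nabla\phi|^2+W(\phi)\right)dx$$
and is Lorentz invariant. Hence a static solution $q$ and a velocity $\ell$
with $|\ell|<1$ give a traveling wave $q(\Lambda_\ell(x-\ell t))$. Here
$\Lambda_\ell$ multiplies the component parallel to $\ell$ by
$(1-|\ell|^2)^{-1/2}$ and fixes the other components. The basic examples are
the kinks of the $\phi^4$, $\phi^6$ and sine-Gordon models on the line, and the
ground states of the focusing Klein--Gordon equation.
\par
For generalized KdV equations, Martel \cite{Ma} proved that exactly one
solution converges in the energy space to a given sum of stable solitons.
Combet \cite{Co} showed that there is an $N$-parameter family of such solutions
when the solitons are unstable. Mizumachi \cite{Mi} proved existence and
uniqueness of $N$-soliton states for FPU lattices. He replaced the variational
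argument by linear estimates in exponentially weighted spaces, which are solved
backward in time. His proof of uniqueness has two steps. Monotonicity of
localized energies first shows that every $N$-soliton state converges
exponentially, and the weighted estimates then compare two such states.
\par
For \eqref{eq:KG}, multi-solitons were constructed by C\^ote and Mu\~noz
\cite{CMu} and by C\^ote and Martel \cite{CMa}. Chen and Jendrej \cite{CJ1}
constructed multi-kinks and proved that they are unique among exponentially
convergent solutions. Whether they are unique without that restriction is
recorded as an open problem by Moutinho \cite[Section 1.1]{Mo}, for two kinks
of the $\phi^6$ model. For ground states, Friederich \cite{Fr} constructed an
$N$-parameter family and showed that it contains every solution that converges
at a sufficiently fast algebraic rate. Chen and Jendrej \cite{CJ2} removed the
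rate for the cubic equation in dimension three. They use Strichartz estimates
for moving potentials, which require the absence of internal modes and
threshold resonances. Uniqueness without a rate is also known for the
kink-antikink pair with zero asymptotic speeds (Jendrej, Kowalczyk and Lawrie
\cite{JKL}). For the classification of multi-solitons of the energy critical
wave equation in dimension five, see Martel and Merle \cite{MM2}.
\par
One difference between \eqref{eq:KG} and the equations of \cite{Ma,Mi} is that
radiation can move faster than the solitons in either direction. It can bounce
between two receding solitons and lose energy at each reflection. If $\eps(t)$
denotes the size of the radiation, the usual energy method gives
$$\eps(t)^2\le C\int_t^\infty\eps(s)^2\,\frac{ds}{s}+Ce^{-ct},$$
and this says nothing unless $\eps$ is already known to decay like a large
power of $1/t$.
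\par
In this paper, we carry out the two steps of \cite{Mi} for \eqref{eq:KG}, with
a different argument for the first one. It rests on two facts. First, the
energy that the radiation will lose is still missing from the solitons, so they
fall behind their asymptotic trajectories by a distance of at least
$c\int^t\eps^2$. If the trajectories converge, then $\eps^2$ is integrable.
Secondly, the dilation identity shows that a quantity comparable to
$t\eps(t)^2$ is almost nondecreasing. The two facts are compatible only if
$\eps$ decays faster than every power.
\par
We work under one of the following hypotheses.
\begin{itemize}
\item[(H1)] (Kinks.) $d=1$ and $W\in C^3(\R)$. The numbers
$\omega_0,\dots,\omega_N$ satisfy $W(\omega_j)=W'(\omega_j)=0<W''(\omega_j)$
and $\omega_{j-1}\ne\omega_j$, and $W>0$ between $\omega_{j-1}$ and $\omega_j$.
The function $q_j$ is a monotone solution of $q''=W'(q)$ going from
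$\omega_{j-1}$ to $\omega_j$, and $-1<\ell_1<\dots<\ell_N<1$. We put $p=2$.
\item[(H2)] (Bound states.) $1\le d\le6$ and
$W(\phi)=\frac12\phi^2-\frac1{p+1}|\phi|^{p+1}$, where $p>1$ and $(d-2)p<d+2$.
Each $q_j\in H^1\setminus\{0\}$ solves $\Delta q=W'(q)$, and the kernel of
$-\Delta+W''(q_j)$ is spanned by $\pd_1q_j,\dots,\pd_dq_j$. The velocities
$\ell_j\in\R^d$ are distinct and $|\ell_j|<1$. We put $\omega_j=0$.
\end{itemize}
The condition on the kernel in (H2) holds when $\pm q_j$ is the ground state
(\cite{Kw,We,CGNT}). Let $n_j$ be the number of negative eigenvalues of
$L_j=-\Delta+W''(q_j)$, and let $n=\sum_jn_j$. Thus $n=0$ for kinks and $n=N$
for ground states. Put $Q_j(x)=q_j(\Lambda_{\ell_j}x)$ and
$\vec Q_j=(Q_j,-\ell_j\cdot\nabla Q_j)$. For
$\xi=(\xi_1,\dots,\xi_N)\in(\R^d)^N$, let
$$\vec U(t;\xi)=\sum_{j=1}^N\vec Q_j(\cdot-\ell_jt-\xi_j)
-\sum_{j=1}^{N-1}(\omega_j,0),$$
and let $U(t;\xi)$ be its first component. We write $\cE=H^1\times L^2$ and
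$\vec\phi=(\phi,\phi_t)$. A solution is always defined on some interval
$[T,\infty)$, with $\vec\phi-\vec U(\cdot;0)\in C([T,\infty);\cE)$ and
$\phi-U(\cdot;0)\in L^p_{loc}([T,\infty);L^{2p})$. We identify two solutions
that agree for large $t$.
\par
Our result is the following.
\begin{theorem}
  \label{thm:1}
Let $x_+\in(\R^d)^N$, and consider the solutions of \eqref{eq:KG} satisfying
\begin{equation}
  \label{eq:conv}
\lim_{t\to\infty}\|\vec\phi(t)-\vec U(t;x_+)\|_\cE=0.
\end{equation}
\begin{itemize}
\item[(i)] Under \textup{(H1)}, there is exactly one such solution.
\item[(ii)] Under \textup{(H2)}, these solutions form an $n$-parameter family
in the following sense. There is a $\delta_1>0$ such that for every large $T$
there are solutions $\phi_{T,b}$ on $[T,\infty)$ satisfying \eqref{eq:conv},
indexed by $b\in\R^n$ with $|b|\le\delta_1$. The map
$b\mapsto\vec\phi_{T,b}(T)$ is Lipschitz and one-to-one. If $\phi$ is any
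solution satisfying \eqref{eq:conv}, then for every large $T$ there is a $b$
such that $\phi=\phi_{T,b}$.
\end{itemize}
In both cases there is a $\beta>0$, depending only on $W$, $q_j$ and $\ell_j$,
such that \eqref{eq:conv} implies
\begin{equation}
  \label{eq:expconv}
\|\vec\phi(t)-\vec U(t;x_+)\|_\cE=O(e^{-\beta t})\quad\text{as $t\to\infty$.}
\end{equation}
\end{theorem}
Part (i) settles the problem stated in \cite{Mo}, for every potential and every
number of kinks. It applies to the $\phi^4$ model, whose kink has both an
internal mode and a threshold resonance.
\begin{remark}
We prove a little more. One may replace $x_+$ in \eqref{eq:conv} by a function
$\xi(t)=o(\log t)$, and then $\xi(t)$ must converge
(Proposition \ref{prop:exp}). We do not decide whether there are radiationless
solutions whose centers drift away from the lines $x=\ell_jt$ logarithmically
or faster.
\end{remark}
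\begin{remark}
The new part of the theorem is \eqref{eq:expconv}. The construction of
exponentially convergent solutions is essentially known \cite{CMu,CMa,CJ1,Fr},
and we include a short proof in the form we need. The dilation identity is due
to Morawetz \cite{Mor}. A multiplier close to $\pd_t+(x/t)\cdot\nabla$ between
the solitons, which loses almost exactly one power of $t$, was used by Martel
and Merle \cite{MM1} to construct multi-solitons. Here no loss beyond that
power can be allowed.
\end{remark}

The paper is arranged as follows. In Section \ref{sec:linear}, we invert the
linearized operator in an exponentially weighted space, using only estimates
for single solitons. In Section \ref{sec:existence}, we construct the solutions
$\phi_{T,b}$. In Section \ref{sec:uniqueness}, we prove \eqref{eq:expconv} and
deduce that there are no other solutions.
\par
We use the following standard properties of the solitons.
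\begin{itemize}
\item[(P1)] At infinity, $q_j$ tends exponentially to its limits, and its first
and second derivatives tend exponentially to zero.
\item[(P2)] The essential spectrum of $L_j$ lies in $(0,\infty)$, and
$\ker L_j=\spann\{\pd_iq_j\}$. The negative eigenvalues are $-\lambda_{jk}^2$
$(1\le k\le n_j,\ \lambda_{jk}>0)$, with orthonormal eigenfunctions $V_{jk}$.
These and their derivatives up to order two are $O(e^{-\lambda_{jk}|y|})$.
\item[(P3)] The mass $M_j=\int(\frac12|\nabla q_j|^2+W(q_j))$ equals
$\int(\mathbf{e}\cdot\nabla q_j)^2$ for each unit vector $\mathbf{e}$
(Pohozaev's identity). Hence $\vec Q_j$ has energy $\gamma_jM_j$, where
$\gamma_j=(1-|\ell_j|^2)^{-1/2}$.
\end{itemize}
\par
We end the introduction with some notation. Let $\Box=\pd_t^2-\Delta$,
$\sigma=\min(1,p-1)$ and $z_j=x-\ell_jt$. Fix $\delta_0\in(0,\frac12)$ with
$|\ell_j|\le1-2\delta_0$ and $|\ell_i-\ell_j|\ge4\delta_0$ for $i\ne j$. Fix
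smooth functions $\hat\chi_j$ on $\R^d$, with compactly supported gradients,
such that $\sum_j\hat\chi_j^2=1$ and $\hat\chi_j(\ell)=1$ for
$|\ell-\ell_j|\le\delta_0$. Under (H1) we also require that $\hat\chi_j$ vanish
to the left of $\ell_{j-1}$ if $j>1$, and to the right of $\ell_{j+1}$ if
$j<N$. Put $\chi_j(t,x)=\hat\chi_j(x/t)$. Let $\psi_0$ be a smooth function
with values in $[0,1]$ that equals $1$ for $|z|\le\frac12$ and $0$ for
$|z|\ge1$. Positive constants $c$ and $C$ may change from line to line, and $c$
depends only on $W$, $q_j$ and $\ell_j$.

\section{Linearization around $N$-soliton like states}
\label{sec:linear}
In the frame that moves with the $j$th soliton, the linearized equation is
$\pd_t\vec u=\cA_j\vec u$, where
$$\cA_j\vec u=\bigl(u_2+\ell_j\cdot\nabla u_1,\;
\Delta u_1-W''(Q_j)u_1+\ell_j\cdot\nabla u_2\bigr).$$
Its flow preserves the symplectic form
$\Omega(\vec u,\vec v)=\int(u_1v_2-u_2v_1)$ and the symmetric form
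$\cH_j(\vec u,\vec v)=\Omega(\cA_j\vec u,\vec v)$. Writing
$\cH_j(\vec u)=\cH_j(\vec u,\vec u)$, we have
\begin{equation}
  \label{eq:H}
\cH_j(\vec u)=\int\left\{(u_2+\ell_j\cdot\nabla u_1)^2+|\nabla u_1|^2
-(\ell_j\cdot\nabla u_1)^2+W''(Q_j)u_1^2\right\}dx.
\end{equation}
The change of variables $y=\Lambda_{\ell_j}x$ shows that $\cH_j$ has Morse
index $n_j$ and that its null space is
$K_j=\spann\{\pd_i\vec Q_j\}=\ker\cA_j$.
\par
In the rest frame $(\tau,y)$ of the soliton, the linearized equation has the
solutions $e^{\pm\lambda_{jk}\tau}V_{jk}(y)$. Since
$\tau=t/\gamma_j-\gamma_j\ell_j\cdot z_j$, they give eigenvectors
$\vec V_{jk}^\pm$ of $\cA_j$ with eigenvalues $\pm\mu_{jk}$, namely
\begin{gather*}
\mu_{jk}=\lambda_{jk}/\gamma_j,\qquad
V_{jk}^\pm(x)=e^{\mp\lambda_{jk}\gamma_j\ell_j\cdot x}
V_{jk}(\Lambda_{\ell_j}x),\\
\vec V_{jk}^\pm=(V_{jk}^\pm,\;\pm\mu_{jk}V_{jk}^\pm
-\ell_j\cdot\nabla V_{jk}^\pm).
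\end{gather*}
They decay exponentially by (P2). Let
\begin{gather*}
a_{jk}^\pm(\vec u)=\Omega(\vec u,\vec V_{jk}^\mp),\qquad
a_j^\pm=(a_{jk}^\pm)_{1\le k\le n_j},\\
E_j^\pm=\spann\{\vec V_{jk}^\pm\}_k,\qquad
E_j^0=\{\vec u\in\cE\,|\,a_j^+(\vec u)=a_j^-(\vec u)=0\}.
\end{gather*}
Along the linearized flow, $\dot a_{jk}^\pm=\pm\mu_{jk}a_{jk}^\pm$. Moreover,
\begin{equation}
  \label{eq:HOmega}
\cH_j(\vec V_{jk}^\pm,\vec u)=\pm\mu_{jk}\Omega(\vec V_{jk}^\pm,\vec u),
\end{equation}
so that $K_j\subset E_j^0$.
\begin{lemma}
  \label{lem:single}
The splitting $\cE=E_j^+\oplus E_j^-\oplus E_j^0$ holds and is invariant under
$e^{t\cA_j}$. For $\vec u\in E_j^0$ and $t\in\R$,
$$\|e^{t\cA_j}\vec u\|_\cE\le C(1+|t|)\|\vec u\|_\cE.$$
\end{lemma}
\begin{proof}
The splitting follows from Claim \ref{cl:coercive}. For $\vec u\in E_j^0$,
write $\vec u(t)=e^{t\cA_j}\vec u=\vec w(t)+\vec k(t)$ with $\vec k\in K_j$ and
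$\la w_1,\nabla Q_j\ra=0$. By the same claim,
$$c\|\vec w(t)\|_\cE^2\le\cH_j(\vec w(t))=\cH_j(\vec u(t))=\cH_j(\vec u).$$
The component $\vec k$ is determined by $\la u_1(t),\nabla Q_j\ra$. The
derivative of this quantity is $\la w_2+\ell_j\cdot\nabla w_1,\nabla Q_j\ra$,
which is bounded by $C\|\vec u\|_\cE$.
\end{proof}

In the rest of this section and in the next one, $U=U(t;x_+)$. Fix $\nu>0$
smaller than all the $\mu_{jk}$. Let $Y_T$ and $X_T$ be the Banach spaces of
functions on $[T,\infty)\times\R^d$ with the norms
\begin{gather*}
\|F\|_{Y_T}=\sup_{t\ge T}e^{\nu(t-T)}\|F\|_{L^1(t,t+1;L^2)},\\
\|g\|_{X_T}=\sup_{t\ge T}e^{\nu(t-T)}\|\vec g(t)\|_\cE+\|\Box g\|_{Y_T},
\end{gather*}
where $\vec g=(g,g_t)$ is required to be continuous in $\cE$. For $g\in X_T$,
put
$$b_j[g]=a_j^-\bigl(\vec g(T,\cdot+\ell_jT+x_{+,j})\bigr),\qquad
b[g]=(b_1[g],\dots,b_N[g])\in\R^n.$$
\begin{lemma}
  \label{lem:linear}
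For large $T$, the map $\cT g=(\Box g+W''(U)g,\,b[g])$ is an isomorphism from
$X_T$ onto $Y_T\times\R^n$, and $\|\cT^{-1}\|$ is bounded independently of $T$.
\end{lemma}
\begin{proof}
We first consider one soliton. Let
$$\cT_jg=\bigl(\Box g+W''(Q_j(\c{}\cdot-\ell_jt-x_{+,j}))g,\;b_j[g]\bigr).$$
Let $\Pi$ be the projection onto $E_j^-$ given by Lemma \ref{lem:single}. In
the moving frame, a solution of $\cT_jg=(F,b_j)$ is
$$e^{(t-T)\cA_j}\vec v+\int_T^te^{(t-s)\cA_j}\Pi(0,F(s))\,ds
-\int_t^\infty e^{(t-s)\cA_j}(I-\Pi)(0,F(s))\,ds,$$
where $\vec v\in E_j^-$ is defined by $a_j^-(\vec v)=b_j$. By Lemma
\ref{lem:single} and the choice of $\nu$, its norm in $X_T$ is at most
$C(|b_j|+\|F\|_{Y_T})$. An element of $\ker\cT_j$ stays in $E_j^+\oplus E_j^0$,
where the backward flow grows at most linearly. Since it decays exponentially,
it vanishes. Thus $\cT_j$ is an isomorphism, uniformly in $T$.
\par
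The first and second derivatives of $\chi_j$ are $O(1/t)$. By Claim
\ref{cl:size}, the potentials in $\cT$ and $\cT_j$ differ by $O(e^{-ct})$ on
the support of $\chi_j$. Also, $\chi_j=1$ near the $j$th soliton and $\chi_j=0$
near the others. It follows that the operator
$$\mathcal{G}(F,b)=\sum_{j=1}^N\chi_j\cT_j^{-1}(\chi_jF,b_j)$$
satisfies $\cT\mathcal{G}=I+O(1/T)$. Hence $\cT$ is onto. For the same reasons,
$$\|\chi_jg\|_{X_T}\le C\|\cT_j(\chi_jg)\|\le C\|\cT g\|+CT^{-1}\|g\|_{X_T}.$$
Since $g=\sum_j\chi_j(\chi_jg)$, we obtain $\|g\|_{X_T}\le C\|\cT g\|$ for
large $T$.
\end{proof}

\section{Construction of $N$-soliton states}
\label{sec:existence}
The function $\phi=U+g$ solves \eqref{eq:KG} if and only if
\begin{equation}
  \label{eq:g}
\Box g+W''(U)g=R-\cN(g),
\end{equation}
where
$$R=\sum_{j=1}^NW'(Q_j(\cdot-\ell_jt-x_{+,j}))-W'(U),\qquad
\cN(g)=W'(U+g)-W'(U)-W''(U)g.$$
By Claim \ref{cl:size}, $\|R(t)\|_{L^2}\le Ce^{-ct}$. We take $\nu$ smaller
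than this rate.
\begin{proposition}
  \label{prop:exist}
There are $\delta_1,\delta_2>0$ such that for every large $T$ and every
$b\in\R^n$ with $|b|\le\delta_1$, equation \eqref{eq:g} has exactly one
solution $g=g_{T,b}$ with $\|g\|_{X_T}\le\delta_2$ and $b[g]=b$. The map
$b\mapsto g_{T,b}\in X_T$ is Lipschitz.
\end{proposition}
\begin{proof}
The problem is $g=\cT^{-1}(R-\cN(g),b)$. We have $\|R\|_{Y_T}\le Ce^{-cT}$. By
Claim \ref{cl:strichartz},
$$\|\cN(g_1)-\cN(g_2)\|_{Y_T}\le C\delta_2^\sigma\|g_1-g_2\|_{X_T}$$
on the ball of radius $\delta_2$ in $X_T$, if $\delta_2$ is small. Choose
$\delta_2$ small, then $\delta_1$ small and $T$ large. By Lemma
\ref{lem:linear}, the right hand side of the problem is then a contraction of
this ball, and it is Lipschitz in $b$.
\end{proof}
\begin{proof}[Proof of the existence part of Theorem \ref{thm:1}]
Put $\phi_{T,b}=U+g_{T,b}$. This solution satisfies \eqref{eq:conv}, and $b$ is
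recovered from $\vec\phi_{T,b}(T)$ as $b[g_{T,b}]$. Under (H1) we have $n=0$,
so there is no parameter.
\end{proof}

\section{Uniqueness}
\label{sec:uniqueness}
The main step is to show that every $N$-soliton state converges exponentially.
\begin{proposition}
  \label{prop:exp}
Assume \textup{(H1)} or \textup{(H2)}. There is a $\beta>0$, depending only on
$W$, $q_j$ and $\ell_j$, with the following property. Let $\phi$ be a solution
of \eqref{eq:KG}, and suppose that a continuous function
$\tilde\xi(t)=o(\log t)$ satisfies
$$\lim_{t\to\infty}\|\vec\phi(t)-\vec U(t;\tilde\xi(t))\|_\cE=0.$$
Then $\tilde\xi(t)$ has a limit $x_+$, and \eqref{eq:expconv} holds.
\end{proposition}
Fix $\phi$ as in the proposition. All times below are at least $T_0$, a large
number that we increase finitely many times. The constants $C$ may depend on
$\phi$, but not on the times.
\begin{lemma}
  \label{lem:modulation}
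There is a $C^1$ function $\xi(t)$ with $\xi(t)-\tilde\xi(t)\to0$ such that
$(g,h)=\vec\phi(t)-\vec U(t;\xi(t))$ satisfies
\begin{equation}
  \label{eq:orth}
\la g,\nabla Q_j(\cdot-\ell_jt-\xi_j)\ra=0\quad\text{for $1\le j\le N$.}
\end{equation}
Let $\eps(t)=\|(g,h)\|_\cE$ and
$a_{jk}^\pm(t)=a_{jk}^\pm\bigl((g,h)(t,\cdot+\ell_jt+\xi_j)\bigr)$. Then
$\eps(t)\to0$ and
\begin{equation}
  \label{eq:modeq}
|\dot\xi|\le C\eps,\qquad
|\dot a_{jk}^\pm\mp\mu_{jk}a_{jk}^\pm|\le C(\eps^{1+\sigma}+e^{-ct}).
\end{equation}
\end{lemma}
\begin{proof}
The derivative of the left hand side of \eqref{eq:orth} with respect to $\xi$
is close to a block diagonal matrix whose blocks are the Gram matrices of
$\pd_1Q_j,\dots,\pd_dQ_j$. Hence the implicit function theorem gives $\xi(t)$.
Omitting the translations, we have
$$\pd_t(g,h)=\Bigl(h,\;\Delta g-W'(U+g)+\sum_iW'(Q_i)\Bigr)
+\sum_i\dot\xi_i\cdot\nabla\vec Q_i.$$
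Differentiating \eqref{eq:orth}, we get $|\dot\xi|\le C\eps$.
\par
Now we differentiate $a_{jk}^\pm$. The linearization around $Q_j$ gives
$\pm\mu_{jk}a_{jk}^\pm$. The term $\dot\xi_j\cdot\nabla\vec Q_j$ gives zero,
because $K_j\subset E_j^0$. The dependence of the translated $\vec V_{jk}^\mp$
on $\xi_j$ gives $O(|\dot\xi|\eps)$. All terms involving another soliton are
$O(e^{-ct})$ by Claim \ref{cl:size}. The nonlinear remainder is bounded
pointwise by $C(|g|^{1+\sigma}+|g|^p)$, so it gives $O(\eps^{1+\sigma})$ by the
Sobolev inequality.
\end{proof}
We write $a(t)$ for the vector of all the $a_{jk}^\pm(t)$, and we put
$e_0=g^2+|\nabla g|^2+h^2$, so that $\int e_0=\eps^2$.
\par
Next we recall the local conservation laws. Let
\begin{gather*}
e=\tfrac12(\phi_t^2+|\nabla\phi|^2)+W(\phi),\qquad P=-\phi_t\nabla\phi,\\
\cL=\tfrac12(\phi_t^2-|\nabla\phi|^2)-W(\phi),\qquad
\Sigma_{ik}=\pd_i\phi\,\pd_k\phi+\delta_{ik}\cL.
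\end{gather*}
Then $\pd_te+\dv P=0$ and $\pd_tP_i+\sum_k\pd_k\Sigma_{ik}=0$. Since
$\Box\phi\in L^1_{loc}L^2$, these identities hold for our solutions in the
sense of distributions, as one sees by mollifying in $x$. Suppose that a scalar
function $A$ and a vector field $B$ are smooth, and that they and their first
derivatives are bounded on bounded time intervals. Then
\begin{equation}
  \label{eq:mult}
\begin{gathered}
\frac{d}{dt}\int(Ae-B\cdot P)\,dx=\int\cK[A,B]\,dx,\\
\cK[A,B]=A_te+(\nabla A-B_t)\cdot P-\sum_{i,k}\pd_kB_i\,\Sigma_{ik}.
\end{gathered}
\end{equation}
The next lemma compares such localized energies with $\eps^2$.
\begin{lemma}
  \label{lem:local}
Let $\rho=\sqrt t$ or $\rho=\delta_0t/4$, and let $C_0\ge1$. Put
$$\cO=\{x\,|\,|z_j|>\rho\text{ for all }j\},\qquad
r=\eps^{2+\sigma}+t^{-1/2}\eps^2+e^{-c\rho}.$$
The following statements hold for large $t$, with $C$ depending on $C_0$.
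\begin{itemize}
\item[(a)] On a component of $\cO$, let $m^2>0$ be the value of $W''$ at the
vacuum $\omega_j$ to which $U$ is close. Replacing $\phi_t$, $\nabla\phi$ and
$W(\phi)$ by $h$, $\nabla g$ and $\frac12m^2g^2$ changes each of $e$, $P$,
$\Sigma$ and $W(\phi)$ by $O(r)$ in $L^1(\cO)$.
\item[(b)] Suppose that $0\le\psi\le1$, that $\psi=1$ for $|z_j|\le\rho$, that
$\psi=0$ for $|z_j|\ge\delta_0t$, and that $|\nabla\sqrt\psi|\le C_0t^{-1/2}$.
Then
$$c\int\psi e_0-C(r+|a|^2)\le\int\psi(e-\ell_j\cdot P)-\frac{M_j}{\gamma_j}
\le C(\eps^2+e^{-c\rho}).$$
\item[(c)] Suppose that $|A|+|B|\le C_0$, and that $(A,B)=A_j(1,\ell_j)$ for
$|z_j|\le2\rho$, where the $A_j$ are positive constants. Put
$$\cQ[A,B]=\int(Ae-B\cdot P)-\sum_{j=1}^N\frac{A_jM_j}{\gamma_j}.$$
Then $|\cQ[A,B]|\le C(\eps^2+e^{-c\rho})$. If moreover $A-|B|\ge1/C_0$, then
\begin{equation}
  \label{eq:lower}
\eps^2\le C\bigl(\cQ[A,B]+C|a|^2+Ce^{-c\rho}\bigr).
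\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The remainder in the second order Taylor expansion of $W(U+g)$ is at most
$C(|g|^{2+\sigma}+|g|^{p+1})$, and its integral is $O(\eps^{2+\sigma})$.
Together with Claim \ref{cl:size}, this gives (a).
\par
For (b), we start from
$$e-\ell_j\cdot P=\tfrac12(\phi_t+\ell_j\cdot\nabla\phi)^2
+\tfrac12\bigl(|\nabla\phi|^2-(\ell_j\cdot\nabla\phi)^2\bigr)+W(\phi).$$
On the support of $\psi$ we may replace $\vec U$ by the translate of
$\vec Q_j$, at the cost of $O(e^{-ct})$. Now we expand in $(g,h)$. The term of
order zero is $M_j/\gamma_j+O(e^{-c\rho})$. In the term of order one, we
integrate by parts and use
$\Delta Q_j-(\ell_j\cdot\nabla)^2Q_j=W'(Q_j)$. Only products of $g$,
$\nabla\psi$ and $\nabla Q_j$ remain, so this term is $O(e^{-c\rho})$. By
\eqref{eq:H}, the term of order two is
$\frac12\cH_j(\vec u)+O(t^{-1/2}\eps^2)$, where $\vec u$ is $\sqrt\psi\,(g,h)$
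translated to the origin. The remainder is $O(\eps^{2+\sigma})$. This proves
the upper bound. By \eqref{eq:orth}, we have
$\la u_1,\nabla Q_j\ra=O(e^{-c\rho})$, and also
$|a_j^\pm(\vec u)|\le|a|+Ce^{-c\rho}$. Hence the lower bound follows from Claim
\ref{cl:coercive}.
\par
For (c), put $\psi_j=\psi_0(z_j/2\rho)^2$. Then
$$Ae-B\cdot P=\sum_jA_j\psi_j(e-\ell_j\cdot P)
+\Bigl(1-\sum_j\psi_j\Bigr)(Ae-B\cdot P).$$
We apply (b) to the first sum, and (a) to the last term, which is supported in
$\cO$. Since $|a|\le C\eps$, the first assertion follows. For the second, we
use
$$\tfrac12A(h^2+|\nabla g|^2+m^2g^2)+hB\cdot\nabla g\ge c(A-|B|)e_0,$$
and absorb $\eps^{2+\sigma}+t^{-1/2}\eps^2$ into $\eps^2$.
\end{proof}

Our first multiplier is the usual one. It shows that $\eps$ varies slowly and
that the unstable and stable modes are negligible.
\begin{lemma}
  \label{lem:slow}
We have
\begin{equation}
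  \label{eq:a}
|a(t)|\le C(\eps(t)^{1+\sigma}+e^{-ct}).
\end{equation}
Moreover, there is a $k_0>0$ such that for $t\le T$,
\begin{align}
  \label{eq:forward}
\eps(T)^2&\le C(T/t)^{k_0}(\eps(t)^2+e^{-ct}),\\
  \label{eq:backward}
\eps(t)^2&\le C(T/t)^{k_0}\eps(T)^2+Ce^{-ct}.
\end{align}
\end{lemma}
\begin{proof}
Let $B=\sum_j\psi_0(z_j/\delta_0t)\ell_j$ and $\cQ_0(t)=\cQ[1,B]$. We use Lemma
\ref{lem:local} with $\rho=\delta_0t/4$. The derivatives of $B$ are $O(1/t)$
and are supported in $\cO$. Hence \eqref{eq:mult} gives
\begin{equation}
  \label{eq:Q0}
|\cQ_0'|\le Ct^{-1}(\eps^2+e^{-ct}),\quad |\cQ_0|\le C(\eps^2+e^{-ct}),\quad
\eps^2\le C(|\cQ_0|+|a|^2+e^{-ct}).
\end{equation}
Choose $\kappa>0$ so that $2\kappa$ is smaller than all the $\mu_{jk}$ and than
the rates $c$ in \eqref{eq:modeq} and \eqref{eq:Q0}. For $T_1\ge T_0$, put
$$\bar\eps(t)=\sup_{s\ge T_1}e^{-\kappa|t-s|}\eps(s),\qquad
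\eta=\sup_{s\ge T_1}\eps(s).$$
Then $\bar\eps\le\eta$ and
$\eps(s)\le\bar\eps(s)\le e^{\kappa|t-s|}\bar\eps(t)$ for $s,t\ge T_1$.
Integrate the equations \eqref{eq:modeq} for $a_{jk}^+$ from $+\infty$, and
those for $a_{jk}^-$ from $T_1$. We find
\begin{equation}
  \label{eq:abar}
|a(t)|\le C\bar\eps(t)^{1+\sigma}+C'e^{-\kappa t}\quad\text{for $t\ge T_1$,}
\end{equation}
where only $C'$ depends on $T_1$. By \eqref{eq:Q0}, for $s,t\ge T_1$,
$$\eps(s)^2\le C\left(\eps(t)^2
+\frac1{T_1}\Bigl|\int_t^s\eps^2\Bigr|+|a(s)|^2+e^{-2\kappa\min(s,t)}\right).$$
Multiply by $e^{-2\kappa|t-s|}$, use \eqref{eq:abar}, and take the supremum
over $s$. This yields
$$\bar\eps(t)^2\le C\eps(t)^2+C(T_1^{-1}+\eta^{2\sigma})\bar\eps(t)^2
+C'e^{-2\kappa t}.$$
Fix $T_1$ so large that the middle term can be absorbed. Then \eqref{eq:abar}
gives \eqref{eq:a}.
\par
By \eqref{eq:a} and \eqref{eq:Q0}, we have $\eps^2\le C(|\cQ_0|+e^{-ct})$ for
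large $t$. Hence $|\cQ_0'|\le k_0t^{-1}|\cQ_0|+Ce^{-ct}$ for some $k_0$.
Gronwall's inequality, applied in the two time directions, proves
\eqref{eq:forward} and \eqref{eq:backward}.
\end{proof}
By \eqref{eq:a}, we may now drop the terms $|a|^2$ from Lemma
\ref{lem:local}. From here on we use that lemma with $\rho=\sqrt t$.
\par
The second multiplier measures how far the solitons fall behind.
\begin{lemma}
  \label{lem:lag}
For $T\ge T_0$,
$$\int_{T_0}^T\eps(t)^2\,dt\le C(1+|\xi(T)|).$$
\end{lemma}
\begin{proof}
Let $\delta>0$ be small. Choose $\psi_*\in C_0^\infty(\R^d)$ with values in
$[0,1]$ such that $\psi_*(z)=1$ for $|z|\le2$ and
$|z||\nabla\psi_*(z)|\le\delta$. A logarithmic cutoff has these properties. Put
$$f(t,x)=\sum_{j=1}^N\gamma_j^2\,(\ell_j\cdot z_j)\,\psi_*(z_j/\sqrt t),\qquad
(A,B)=(1-f_t,\nabla f).$$
For large $t$ the terms of $f$ have disjoint supports. Since
$1+\gamma_j^2|\ell_j|^2=\gamma_j^2$, on the support of the $j$th term we have
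$$(A,B)=(1-\psi_*)(1,0)+\psi_*\gamma_j^2(1,\ell_j)+O(\delta),$$
and the error vanishes for $|z_j|\le2\sqrt t$. Now
$\gamma_j^2(1-|\ell_j|)\ge\frac12$, so $A-|B|\ge\frac14$ if $\delta$ is small.
Thus Lemma \ref{lem:local}(c) applies with $A_j=\gamma_j^2$.
\par
Letting $t\to\infty$ in the conserved energy and using (P3), we see that
$E=\sum_j\gamma_jM_j=\sum_jA_jM_j/\gamma_j$. Therefore, by \eqref{eq:mult},
$$\cQ[A,B]=-\int(f_te+\nabla f\cdot P)=-\frac{d}{dt}\int fe.$$
Integrating \eqref{eq:lower}, we obtain
$$\int_{T_0}^T\eps^2\,dt\le C+C\Bigl|\int f(T)e(T)\,dx\Bigr|.$$
We have $|f|\le C\min(\sqrt t,|z_1|,\dots,|z_N|)$ and
$|e|\le C(e_0+|g|^{p+1}+\sum_je^{-c|z_j-\xi_j|})$. Hence
$$\int_{T_0}^T\eps^2\,dt\le C\bigl(1+|\xi(T)|+\sqrt T\eps(T)^2\bigr).$$
Averaging \eqref{eq:forward} over $t\in[T/2,T]$ gives, for $T\ge2T_0$,
\begin{equation}
  \label{eq:average}
\eps(T)^2\le\frac CT\int_{T/2}^T\eps^2\,dt+Ce^{-cT}.
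\end{equation}
So the term $\sqrt T\eps(T)^2$ can be absorbed when $T$ is large. For bounded
$T$ there is nothing to prove.
\end{proof}

The third multiplier is the dilation field $(A,B)=(t,x)$. We modify it near the
solitons, and near the light cone, where it ceases to be timelike.
\begin{lemma}
  \label{lem:dilation}
There is a $\delta\in(0,1)$ such that for $T_0\le t_1\le T$,
$$t_1\eps(t_1)^2\le C\left(T\eps(T)^2
+\int_{t_1}^T(\eps^\sigma+t^{-\delta/2})\eps^2\,dt+e^{-c\sqrt{t_1}}\right).$$
\end{lemma}
\begin{proof}
Put $t_0=\delta_0t_1/2$ and consider $t\ge t_1$. Let $\zeta_0$ be smooth and
nondecreasing, with $\zeta_0=0$ on $(-\infty,0]$ and $\zeta_0=1$ on
$[1,\infty)$. For a small $\delta$ to be fixed below, let $\psi_1$ be a smooth
positive function on $[0,\infty)$ such that $\psi_1(s)=1$ for $s\le2$,
$\psi_1(s)$ is a multiple of $s^{-\delta}$ for $s\ge4$, and
$0\le-s\psi_1'\le\delta\psi_1$. Define
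\begin{gather*}
\zeta=\zeta_0\Bigl(\frac{t-t_0-|x|}{t_0}\Bigr),\qquad
\psi_j=\psi_1\Bigl(\frac{|z_j|}{\sqrt t}\Bigr)
\psi_0\Bigl(\frac{z_j}{\delta_0t}\Bigr)^2,\qquad
\theta=\zeta-\sum_{j=1}^N\psi_j,\\
(A,B)=(t_0,0)+\zeta\,(t-t_0,x)-\sum_{j=1}^N\psi_j\,(0,z_j).
\end{gather*}
The balls $|z_j|\le\delta_0t$ are disjoint. On each of them
$t-|x|\ge\delta_0t\ge2t_0$, so $\zeta=1$ and
$$(A,B)=(1-\psi_j)(t,x)+\psi_j\,t(1,\ell_j).$$
Thus $0\le\theta\le1$ everywhere, while $\theta=0$ and $(A,B)=t(1,\ell_j)$ for
$|z_j|\le2\sqrt t$. Moreover,
\begin{equation}
  \label{eq:timelike}
|A|+|B|\le2t,\qquad A-|B|\ge t_0.
\end{equation}
The functions $\psi_j$ satisfy the assumptions of Lemma \ref{lem:local}(b). On
the set where the factor $\psi_0$ is not constant,
$\psi_1=O(t^{-\delta/2})$. Hence
\begin{equation}
  \label{eq:dpsi}
|z_j|(|\pd_t\psi_j|+|\nabla\psi_j|)\le3\delta\psi_j+Ct^{-\delta/2},\qquad
|\Box\psi_j|\le C/t.
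\end{equation}
We also have $0\le\zeta_t\le C/t_0$ and $\Box\zeta=(d-1)\zeta_t/|x|$. On the
support of $\zeta_t$ we have $|x|\ge t-2t_0\ge t/2$. Therefore
$|\Box\theta|\le C/t$. All these constants are independent of $t_1$.
\par
Now we compute $\cK[A,B]$. By \eqref{eq:mult},
$$\cK[t_0,0]=0,\qquad \cK[t,x]=2W-(d-1)\cL,\qquad
\cK[t,t\ell_j]=e-\ell_j\cdot P.$$
Since $-(0,z_j)=t(1,\ell_j)-(t,x)$, it follows that
\begin{equation}
  \label{eq:K}
\cK[A,B]=\theta\bigl(2W-(d-1)\cL\bigr)
+\sum_{j=1}^N\psi_j(e-\ell_j\cdot P)+I+II,
\end{equation}
where $I$ contains the derivatives of $\zeta$ and $II$ contains those of the
$\psi_j$. Let $\phi_r$ and $\nabla_\perp\phi$ be the radial and angular parts
of $\nabla\phi$. Using $\nabla\zeta=-\zeta_tx/|x|$, we find
\begin{align*}
I&=\zeta_t\left\{\frac{t-t_0+|x|}2(\phi_t+\phi_r)^2
+(t-t_0-|x|)\Bigl(\frac12|\nabla_\perp\phi|^2+W\Bigr)\right\},\\
II&=\sum_{j=1}^N\Bigl(\pd_t\psi_j\,z_j\cdot P
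+\sum_{i,k}\pd_k\psi_j\,(z_j)_i\Sigma_{ik}\Bigr).
\end{align*}
The functions $\theta$, $I$ and $II$ are supported in $\cO$, and
$0\le\zeta_t\,(t-t_0-|x|)\le C$. By Lemma \ref{lem:local}(a), the negative part
of $W(\phi)$ is $O(r)$ in $L^1(\cO)$. Hence
$$\int(2\theta W+I)\ge-Cr.$$
By \eqref{eq:dpsi} and Lemma \ref{lem:local}(a),
$$\int|II|\le C_1\delta\sum_j\int\psi_je_0+C(t^{-\delta/2}\eps^2+r),$$
where $C_1$ is independent of $\delta$. Fix $\delta$ so that $C_1\delta$ is
smaller than the constant $c$ in front of $\int\psi e_0$ in Lemma
\ref{lem:local}(b). Then \eqref{eq:K} gives
\begin{equation}
  \label{eq:Klower}
\int\cK[A,B]+(d-1)\int\theta\cL\ge\sum_{j=1}^N\frac{M_j}{\gamma_j}
-C(t^{-\delta/2}\eps^2+r).
\end{equation}
\par
It remains to remove the term $\theta\cL$, which occurs only for $d\ge2$, and
hence only under (H2). In that case put
$$J(t)=\frac{d-1}2\int\Bigl(\theta\phi\phi_t-\frac12\theta_t\phi^2\Bigr)dx,$$
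and put $J=0$ if $d=1$. Since $\theta$ is supported in $\cO$, we have
$|J|\le C(\eps^2+e^{-c\sqrt t})$. By \eqref{eq:KG}, for $d\ge2$,
$$J'=\frac{d-1}2\int\left\{\theta\Bigl(2\cL
+\frac{p-1}{p+1}|\phi|^{p+1}\Bigr)-\frac12(\Box\theta)\phi^2\right\}dx
\ge(d-1)\int\theta\cL-Cr.$$
Define
$$\cS(t)=\int(Ae-B\cdot P)-t\sum_{j=1}^N\frac{M_j}{\gamma_j}+J(t)
=t\,\cQ[A/t,B/t]+J(t).$$
By \eqref{eq:mult} and \eqref{eq:Klower},
\begin{equation}
  \label{eq:S}
\cS'(t)\ge-C(\eps^\sigma+t^{-\delta/2})\eps^2-Ce^{-c\sqrt t}.
\end{equation}
By \eqref{eq:timelike} and Lemma \ref{lem:local}(c),
$\cS(T)\le C(T\eps(T)^2+e^{-c\sqrt T})$. At $t=t_1$ we have in addition
$(A-|B|)/t\ge\delta_0/2$, so \eqref{eq:lower} applies and gives
$$\cS(t_1)\ge C^{-1}t_1\eps(t_1)^2-Ce^{-c\sqrt{t_1}}$$
for large $t_1$. Integrating \eqref{eq:S} over $[t_1,T]$ completes the proof.
\end{proof}

We can now combine the three estimates.
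\begin{proof}[Proof of Proposition \ref{prop:exp}]
Since $\xi(t)=o(\log t)$, Lemma \ref{lem:lag} gives
$\int_{T_0}^T\eps^2\,dt=o(\log T)$. This and \eqref{eq:average} imply
\begin{equation}
  \label{eq:first}
\liminf_{T\to\infty}T\eps(T)^2=0,\qquad \eps(t)^2\le C\,\frac{\log t}{t}.
\end{equation}
Put $\alpha=\min(\delta/2,\sigma/3)$. In Lemma \ref{lem:dilation}, let
$T\to\infty$ along a sequence on which $T\eps(T)^2\to0$. By \eqref{eq:first} we
have $\eps(s)^\sigma\le Cs^{-\alpha}$, so
\begin{equation}
  \label{eq:boot}
t\eps(t)^2\le C\int_t^\infty s^{-\alpha}\eps(s)^2\,ds+Ce^{-c\sqrt t}.
\end{equation}
If $\eps(t)^2=O(t^{-k})$ with $k>1-\alpha$, then \eqref{eq:boot} gives
$\eps(t)^2=O(t^{-k-\alpha})$. By \eqref{eq:first}, we can start with
$k=1-\alpha/2$. Hence $\eps(t)^2=O(t^{-k})$ for every $k$.
\par
Letting $T\to\infty$ in \eqref{eq:backward}, we conclude that
$\eps(t)^2\le Ce^{-ct}$. By \eqref{eq:modeq}, $\xi(t)$ converges exponentially
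to a limit $x_+$, which is also the limit of $\tilde\xi(t)$. Finally,
$$\|\vec\phi(t)-\vec U(t;x_+)\|_\cE\le\eps(t)+C|\xi(t)-x_+|,$$
and \eqref{eq:expconv} follows.
\end{proof}

\begin{proof}[Proof of the uniqueness part of Theorem \ref{thm:1}]
Take $\nu<\beta$ in Sections \ref{sec:linear} and \ref{sec:existence}. Let
$\phi$ satisfy \eqref{eq:conv}. Proposition \ref{prop:exp}, with
$\tilde\xi\equiv x_+$, gives \eqref{eq:expconv}. Put $g=\phi-U(\cdot;x_+)$. By
\eqref{eq:g} and Claim \ref{cl:strichartz}, for $t\le s\le t+1$,
$$\|g\|_{S([t,s])}\le Ce^{-\nu t}+C\|g\|_{S([t,s])}^{1+\sigma}$$
as long as the left hand side is small. That side is continuous in $s$, and it
is $O(e^{-\beta t})$ at $s=t$. Hence $\|g\|_{S([t,t+1])}\le Ce^{-\nu t}$ for
large $t$. By \eqref{eq:g}, the same bound holds for
$\|\Box g\|_{L^1(t,t+1;L^2)}$.
\par
Thus $\|g\|_{X_T}\le Ce^{-\nu T}$. For every large $T$ we therefore have
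$\|g\|_{X_T}\le\delta_2$, and $b=b[g]$ satisfies $|b|\le\delta_1$. Proposition
\ref{prop:exist} shows that $\phi=\phi_{T,b}$. This proves (ii). Under (H1)
there is no parameter $b$, so any two solutions satisfying \eqref{eq:conv}
agree for large $t$. This proves (i).
\end{proof}

\appendix
\section{Estimates on the solitons and the nonlinearity}
\label{sec:appendix}
We collect the standard estimates used above. The first one follows directly
from (P1), since $W'$ is locally Lipschitz and vanishes at the $\omega_j$, and
$W''$ is locally H\"older continuous.
\begin{claim}
  \label{cl:size}
Let $t$ be large, $|\xi|\le\sqrt t/2$ and $U=U(t;\xi)$. On the support of
$\chi_j(t)$, the difference $\vec U-\vec Q_j(\cdot-\ell_jt-\xi_j)$ and its
gradient are $O(e^{-ct})$ in $L^2\cap L^\infty$. Moreover,
$$\Bigl\|W'(U)-\sum_jW'(Q_j(\cdot-\ell_jt-\xi_j))\Bigr\|_{L^2}\le Ce^{-ct}.$$
Let $\sqrt t\le\rho\le\delta_0t$. On each component of
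$\{x\,|\,|z_j|>\rho\text{ for all }j\}$, there is a vacuum $\omega_i$ such that
$\vec U-(\omega_i,0)$ and its gradient are $O(e^{-c\rho})$ in
$L^2\cap L^\infty$.
\end{claim}
The next claim is of the type proved in \cite{CMu,CMa}. We give a short proof.
\begin{claim}
  \label{cl:coercive}
The functionals $a_j^\pm$ vanish on $E_j^\mp$ and map $E_j^\pm$ isomorphically
onto $\R^{n_j}$. For $\vec u\in\cE$,
$$\cH_j(\vec u)\ge c\|\vec u\|_\cE^2
-C\left(|a_j^+(\vec u)|^2+|a_j^-(\vec u)|^2+|\la u_1,\nabla Q_j\ra|^2\right).$$
\end{claim}
\begin{proof}
Since $\cH_j$ is symmetric and $\Omega$ is antisymmetric, \eqref{eq:HOmega}
shows that both forms vanish on $E_j^+\times E_j^+$ and on
$E_j^-\times E_j^-$. This gives the first assertion about $a_j^\pm$.
\par
Suppose that $\vec u\in E_j^0$ and $\cH_j(\vec u)\le0$. By \eqref{eq:HOmega},
$\cH_j\le0$ on $\R\vec u+E_j^++K_j$. A subspace on which $\cH_j\le0$ has
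dimension at most $n_j+d=\dim(E_j^+\oplus K_j)$. Hence
$\vec u\in E_j^+\oplus K_j$. In the same way $\vec u\in E_j^-\oplus K_j$. The
spaces $E_j^+$, $E_j^-$ and $K_j$ belong to different eigenvalues of $\cA_j$,
so $\vec u\in K_j$. In particular $E_j^\pm\cap E_j^0=\{0\}$, which gives the
isomorphisms.
\par
We have also shown that $\cH_j(\vec u)>0$ if $\vec u\in E_j^0\setminus\{0\}$
and $\la u_1,\nabla Q_j\ra=0$. The form $\cH_j$ is the sum of a coercive form
and a compact one. If the inequality failed for all constants, there would be
unit vectors $\vec u_k$ with $\limsup\cH_j(\vec u_k)\le0$ on which the three
functionals tend to zero. Any weak limit would vanish by what we have just
shown. Then $\liminf\cH_j(\vec u_k)>0$, a contradiction.
\end{proof}
For an interval $I$ of length at most one, let
$$\|g\|_{S(I)}=\sup_{t\in I}\|\vec g(t)\|_\cE+\|g\|_{L^p(I;L^{2p})}.$$
\begin{claim}
  \label{cl:strichartz}
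We have
$$\|g\|_{S(I)}\le C\Bigl(\sup_{t\in I}\|\vec g(t)\|_\cE
+\|\Box g\|_{L^1(I;L^2)}\Bigr).$$
If $\|g_1\|_{S(I)}$ and $\|g_2\|_{S(I)}$ are small, then
$$\|\cN(g_1)-\cN(g_2)\|_{L^1(I;L^2)}
\le C\bigl(\|g_1\|_{S(I)}+\|g_2\|_{S(I)}\bigr)^\sigma\|g_1-g_2\|_{S(I)}.$$
\end{claim}
\begin{proof}
For $d\le2$ the first estimate is the Sobolev inequality. For $3\le d\le6$, put
$p_*=(d+2)/(d-2)$. The Strichartz estimate for the wave equation bounds the
norm of $g$ in $L^{p_*}(I;L^{2p_*})$ by the right hand side (see \cite{KT}). We
interpolate with $L^\infty(I;L^2)$ and use $p<p_*$ and $|I|\le1$. The second
estimate follows from H\"older's inequality and
$$|\cN(g_1)-\cN(g_2)|\le C\sum_{i=1}^2(|g_i|^\sigma+|g_i|^{p-1})|g_1-g_2|,$$
because $1<1+\sigma\le p$. Under (H1), this pointwise bound holds since the
$g_i$ are bounded.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai,
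Spectra of linearized operators for NLS solitary waves,
SIAM J. Math. Anal. 39 (2007).
\bibitem{CJ1} G. Chen and J. Jendrej,
Kink networks for scalar fields in dimension $1+1$,
Nonlinear Anal. 215 (2022).
\bibitem{CJ2} G. Chen and J. Jendrej,
Asymptotic stability and classification of multi-solitons for Klein--Gordon
equations, Comm. Math. Phys. 405 (2024).
\bibitem{Co} V. Combet,
Multi-soliton solutions for the supercritical gKdV equations,
Comm. Partial Differential Equations 36 (2011).
\bibitem{CMa} R. C\^ote and Y. Martel,
Multi-travelling waves for the nonlinear Klein--Gordon equation,
Trans. Amer. Math. Soc. 370 (2018).
\bibitem{CMu} R. C\^ote and C. Mu\~noz,
Multi-solitons for nonlinear Klein--Gordon equations,
Forum Math. Sigma 2 (2014).
\bibitem{Fr} X. Friederich,
On existence and uniqueness of asymptotic $N$-soliton-like solutions of the
nonlinear Klein--Gordon equation, Math. Z. 302 (2022).
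\bibitem{JKL} J. Jendrej, M. Kowalczyk and A. Lawrie,
Dynamics of strongly interacting kink-antikink pairs for scalar fields on a
line, Duke Math. J. 171 (2022).
\bibitem{KT} M. Keel and T. Tao,
Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Kw} M. K. Kwong,
Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$,
Arch. Rational Mech. Anal. 105 (1989).
\bibitem{Ma} Y. Martel,
Asymptotic $N$-soliton-like solutions of the subcritical and critical
generalized Korteweg--de Vries equations, Amer. J. Math. 127 (2005).
\bibitem{MM1} Y. Martel and F. Merle,
Construction of multi-solitons for the energy-critical wave equation in
dimension 5, Arch. Ration. Mech. Anal. 222 (2016).
\bibitem{MM2} Y. Martel and F. Merle,
Classification of multi-solitons in one sense of time for the 5D
energy-critical wave equation, arXiv:2609.09967.
\bibitem{Mi} T. Mizumachi,
$N$-soliton states of the FPU lattices, arXiv preprint, 2010.
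\bibitem{Mor} C. S. Morawetz,
The decay of solutions of the exterior initial-boundary value problem for the
wave equation, Comm. Pure Appl. Math. 14 (1961).
\bibitem{Mo} A. Moutinho,
On the kink-kink collision problem for the $\phi^6$ model with low speed,
arXiv:2211.09749.
\bibitem{We} M. I. Weinstein,
Modulational stability of ground states of nonlinear Schr\"odinger equations,
SIAM J. Math. Anal. 16 (1985).
\end{thebibliography}
\end{document}
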